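\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bN}{\mathbf N}
\newcommand{\dbar}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\sol}{{\mathrm{sol}}}
\newcommand{\rad}{{\mathrm{rad}}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

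\begin{document}
\title[DNLS without Spectral Assumptions]{Long-Time Behavior of Solutions to the Derivative Nonlinear Schr\"odinger Equation without Spectral Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the large-time behavior of every solution of the derivative nonlinear Schr\"odinger equation with data in $H^{2,2}(\R)$. Spectral singularities and infinitely many eigenvalues of any multiplicities are allowed. Away from a compact null set of velocities we obtain the radiation with error $O(t^{-5/4})$, and this exponent is optimal. Soliton resolution always holds in $L^\infty$. In $L^2$ it holds exactly when the reciprocal transmission coefficient has no singular inner factor. This is so for data decaying like $e^{-c|x|^{1/2}}$. For each $\gamma<1/2$ it fails for some Schwartz data of arbitrarily small mass decaying like $e^{-|x|^\gamma}$.
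\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the behavior as $t\to\infty$ of solutions of the derivative nonlinear Schr\"odinger equation (DNLS)
\begin{equation}\label{u}
iu_t+u_{xx}=i(|u|^2u)_x,\qquad x\in\R,
\end{equation}
with data in $H^{2,2}(\R)=\{f:\ f'',\ \jp{x}^2f\in L^2\}$. The gauge transformation $q=u\exp(-i\int_{-\infty}^x|u|^2)$ preserves this space and turns \eqref{u} into
\begin{equation}\label{q}
iq_t+q_{xx}+iq^2\bar q_x+\tfrac12|q|^4q=0,\qquad q(\cdot,0)=q_0 .
\end{equation}
Since $\bar q(-x,-t)$ is again a solution, we consider only $t\to+\infty$.

Kaup and Newell \cite{KN} showed that DNLS is integrable. For Schwartz data with neither eigenvalues nor spectral singularities, Kitaev and Vartanian \cite{KV} found the leading asymptotics with error $O(t^{-1}\log t)$ by the method of Deift and Zhou \cite{DZ93}. Higher-order expansions for Schwartz data are studied in \cite{DZ94,Va}. Under the same spectral hypothesis, Liu, Perry and Sulem \cite{LPS2} treated $H^{2,2}$ data with error $O(t^{-3/4})$, using the $\dbar$ method of Dieng and McLaughlin \cite{DM}. With Jenkins \cite{JLPS2} they proved soliton resolution in space-time cones, with the same error, for generic data: finitely many simple eigenvalues and no spectral singularities. Byars \cite{By} obtained modified scattering for small solutions by PDE methods.

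All solutions with data in $H^{2,2}$ are global \cite{JLPS3}, but the effect of spectral singularities on their large-time behavior was left open in that paper. For focusing NLS, Kamvissis \cite{Ka} analyzed a single spectral singularity, and Borghese, Jenkins and McLaughlin \cite{BJM} expected their asymptotics to persist in cones avoiding the singularities. Zhou \cite{Zh} showed that even Schwartz data for NLS can have infinitely many eigenvalues or singularities. Here we make no spectral assumption.

To state the results, recall the spectral problem
\begin{equation}\label{L}
\psi_x=\mat{-iz-\frac i2|q|^2}{\zeta q}{\zeta\bar q}{iz+\frac i2|q|^2}\psi,\qquad z=\zeta^2 .
\end{equation}
For $\im z\ge0$ we take $\zeta$ in the closed first quadrant. Put
\[
\xi=-\frac{x}{4t},\qquad \varphi=2i(zx+2z^2t)=4it(z-\xi)^2-4it\xi^2 .
\]
The Jost solutions are $m_\pm e^{\pm\varphi/2}$, where $m_-\to(1,0)^T$ as $x\to-\infty$ and $m_+\to(0,1)^T$ as $x\to+\infty$. We write
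\begin{equation}\label{M}
M=(m_-,m_+)=\mat{A_-}{\zeta B_+}{\zeta B_-}{A_+},\qquad a=\det M,
\end{equation}
and $b=\lim_{x\to-\infty}e^{\varphi}B_+$ for real $z$. The functions $a$ and $b$ depend only on $z$, and $|a|^2=1+z|b|^2$ on $\R$. As in \cite{LPS2}, where our $a$ is called $\breve a$, set
\[
\rho=b/\bar a,\qquad \kappa=\frac1\pi\log|a|=-\frac1{2\pi}\log(1-z|\rho|^2).
\]

The function $a$ is analytic in $\C^+$, continuous up to $\R$, and tends to $1$ at infinity. Its zero set $\cZ\subset\overline{\C^+}$ is compact and misses $[0,\infty)$. It consists of the \emph{eigenvalues} $z_j\in\C^+$, with multiplicities $n_j$, and a null set of real zeros, the \emph{spectral singularities}. Hence
\[
K=\{\re z:\ z\in\cZ\}
\]
is a compact set of measure zero. The canonical factorization \cite[Ch.~II]{Ga} reads
\begin{equation}\label{fact}
a(z)=\cB(z)\exp\Big(-\frac i2\int\frac{s\,d\mu(s)}{s-z}\Big),\qquad
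\cB(z)=\prod_j\Big(\frac{z-z_j}{z-\bar z_j}\Big)^{n_j},
\end{equation}
where
\[
d\mu=\frac{2\kappa(s)}{s}\,ds+d\nu .
\]
Here $\nu\ge0$ is a finite singular measure on $\cZ\cap\R$; it represents the singular inner factor of $a$. We also define the positive measure
\[
\fm=\mu+\sum_j4n_j(\pi-\arg z_j)\,\delta_{\re z_j}.
\]

For $\xi\notin K$ write $a=a_<a_>$, where $a_<$ is formed as in \eqref{fact} from the $z_j$ with $\re z_j<\xi$ and from $\mu|_{(-\infty,\xi)}$. Let
\[
r(\xi)=\rho(\xi)\lim_{s\downarrow\xi}\,(s-\xi)^{-2i\kappa(\xi)}a_<(s)^{-2}.
\]
The \emph{radiation} is
\begin{gather*}
q_\rad(x,t)=t^{-1/2}\alpha(\xi)\,e^{ix^2/(4t)-i\kappa(\xi)\log(8t)},\\
|\alpha(\xi)|^2=\frac{\kappa(\xi)}{2\xi},\qquad
\arg\alpha(\xi)=\frac{3\pi}4+\arg\Gamma(1+i\kappa(\xi))+\arg r(\xi).
\end{gather*}

\begin{theorem}\label{T1}
Let $q_0\in H^{2,2}(\R)$ and $\eps>0$. As $t\to+\infty$, uniformly for all $x$ with $\dist(\xi,K)\ge\eps$,
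\begin{align}
q(x,t)&=q_\rad(x,t)+O(t^{-5/4}),\label{T1a}\\
\int_{-\infty}^x|q(y,t)|^2dy&=\fm((\xi,\infty))+O(t^{-3/4}),\label{T1b}\\
u(x,t)&=e^{i\fm((\xi,\infty))}q_\rad(x,t)+O(t^{-5/4}).\label{T1c}
\end{align}
The exponent $5/4$ in \eqref{T1a} cannot be increased, even among data with $K=\emptyset$.
\end{theorem}

The case $K=\emptyset$ is the setting of \cite{LPS2}. There Theorem \ref{T1} improves the error from $t^{-3/4}$ to $t^{-5/4}$, and it makes the result for $u$ uniform up to and including $\xi=0$.

At each eigenvalue there is a nonvanishing analytic germ $c_j$, independent of $(x,t)$, with
\begin{equation}\label{norming}
m_--\zeta c_je^{\varphi}m_+=O((z-z_j)^{n_j}).
\end{equation}
Its first $n_j$ Taylor coefficients are the norming constants. With $\sgn0=0$, put
\begin{equation}\label{cplus}
c_j^+(z)=c_j(z)\exp\Big(\frac i2\int\sgn(s-\re z_j)\,\frac{s\,d\mu(s)}{s-z}\Big).
\end{equation}
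Let $q_N$ be the multisoliton solution of \eqref{q} with $b=0$ and discrete data $(z_j,n_j,c_j^+)_{j\le N}$. It is $0$ if there are no eigenvalues.

\begin{theorem}\label{T2}
Let $q_0\in H^{2,2}(\R)$. As $N\to\infty$, $q_N(t)$ converges in $L^2\cap L^\infty$, uniformly in $t$, to a limit $q_\sol(t)$. Moreover
\begin{align}
\lim_{t\to+\infty}\|q(t)-q_\sol(t)\|_{\infty}&=0,\label{T2a}\\
\lim_{t\to+\infty}\|q(t)-q_\sol(t)-q_\rad(t)\|_{2}^2&=\nu(\R).\label{T2b}
\end{align}
\end{theorem}

\begin{theorem}\label{T3}
\textup{(i)} If $q_0\in H^{2,2}(\R)$ and $e^{\delta|x|^{1/2}}q_0\in L^1$ for some $\delta>0$, then $\cZ$ is finite and $\nu=0$.

\textup{(ii)} For each $\gamma\in(0,1/2)$ there are Schwartz data $q_0=O(e^{-|x|^\gamma})$, of arbitrarily small $L^2$ norm, which have no eigenvalues and for which $\nu$ is a nonzero point mass.
\end{theorem}

\begin{remark}
The solutions in (ii) contradict soliton resolution in $L^2$, whatever phase correction is given to the radiation. They tend to zero uniformly, by \eqref{T2a}. By \eqref{T1b}, the distribution of their mass in the variable $\xi$ converges to a measure with an atom. So they are not $L^2$-asymptotic to any $t^{-1/2}f(x/t)e^{i\phi(x,t)}$ with $f\in L^2$ and $\phi$ real. A different failure of modified scattering, for defocusing NLS with slowly decaying data, was found by Chen \cite{Ch}.
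\end{remark}

\begin{remark}
We obtain no rate in Theorem \ref{T2}, and we do not determine the profile of the part of the solution carried by $\nu$. Slowly decaying data, such as algebraic solitons, are not covered.
\end{remark}

\section{Summary of the Proof}

\textbf{Step 1} (Section \ref{s:jost}). We replace $m_-/a$ by a solution that stays regular at all zeros of $a$. This combines Zhou's cutoff \cite{Zh,JLPS3} with the entire propagator used by Bilman and Miller \cite{BM}. We also bound $M$ uniformly in $(x,t)$.

\textbf{Step 2} (Sections \ref{s:def}--\ref{s:gauge}). For $\xi\notin K$ we deform to a $\dbar$-problem without poles, following \cite{DM,LPS2}. The first correction to the model problem drops out by parity. This gives Theorem \ref{T1}.

\textbf{Step 3} (Section \ref{s:sol}). We construct $q_\sol$ by the dressing method \cite{ZS} and show that its mass does not spread.

\textbf{Step 4} (Section \ref{s:res}). We identify all limits of $M$ along sequences $(x_n,t_n)$ with $t_n\to\infty$. They are reflectionless, in the spirit of Remling's theorem \cite{Re}. The delicate case is an atom of $\nu$ at the limit of $\xi_n$. There we differentiate in $z$, an idea suggested by the isomonodromic description of rogue waves of infinite order in \cite{BLM}.

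\textbf{Step 5} (Section \ref{s:sing}). We prove Theorem \ref{T3}. The exponent $1/2$ and the argument for (i) go back to Pavlov's work on non-selfadjoint Schr\"odinger operators \cite{Pa}. For (ii) we join two half-line potentials.

\section{The Jost Solutions}\label{s:jost}

Write $f^*(z)=\overline{f(\bar z)}$. We use the following known results. The first three need no spectral hypothesis.

\begin{enumerate}
\item[(a)] Equation \eqref{q} has a unique solution in $C(\R;H^{2,2})$ \cite{JLPS3}. The $H^{1/2}$ norm of $u(t)$ is bounded \cite{BP}. By conservation of energy and $H^{1/2}\subset L^6$, so is $\|q(t)\|_{H^1}$.

\item[(b)] (\cite[\S\S3--4]{LPS1}, \cite{JLPS1}.) For fixed $t$, the functions $A_\pm$ and $(z+i)B_\pm$ are analytic in $\C^+$, and bounded and continuous for $(x,z)\in\R\times\overline{\C^+}$. We have $A_\pm\to1$ as $z\to\infty$ uniformly in $x$, and $(A_\pm,B_\pm)\to(1,0)$ as $x\to\pm\infty$ uniformly in $z$. On the real $z$-axis, $A_\pm-1$ and $B_\pm$ lie in $L^2\cap H^2_{\rm loc}$, while $a-1\in H^2$ and $b\in H^{2,2}$. There $|A_\pm|^2-z|B_\pm|^2=1$ and
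\begin{align}
A_-&=aA_+^*-zb^*e^{\varphi}B_+,& B_-&=aB_+^*-b^*e^{\varphi}A_+,\label{S1}\\
A_+&=aA_-^*+zbe^{-\varphi}B_-,& B_+&=aB_-^*+be^{-\varphi}A_-.\label{S2}
\end{align}

\item[(c)] (\cite{KN,LPS1}.) The Jost solutions also solve the time equation of the Lax pair. Both Lax matrices are polynomial in $\zeta$ and skew-Hermitian for $\zeta\in i\R$. So the propagator between two points of space-time is entire in $\zeta$ and unitary for $z<0$.

\item[(d)] (\cite{LPS1,JLPS1,Lee}.) Every $\rho\in H^{2,2}$ with $1-z|\rho|^2>0$ is the reflection coefficient of a potential in $H^{2,2}$ with $\cZ=\emptyset$. This potential is Schwartz if $\rho$ is.
\end{enumerate}
By \eqref{L}, the substitution $q(x)\mapsto-\overline{q(-x)}$ exchanges $(A_+,B_+)(x)$ and $(A_-,B_-)(-x)$.

\begin{lemma}\label{div}
There are functions $c,\check c$, analytic in $\C^+$, continuous on $\overline{\C^+}$ and independent of $(x,t)$, such that
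\[
v=\frac{m_--\zeta ce^{\varphi}m_+}{a},\qquad
\check v=\frac{m_+-\zeta\check ce^{-\varphi}m_-}{a}
\]
are analytic in $\C^+$ and continuous on $\overline{\C^+}$. For $z<0$ we have $|v|,|\check v|\le2$. The functions $(b^*+c)/a$ and $(b-\check c)/a$ belong to $H^2_{\rm loc}(\R)$.
\end{lemma}

\begin{proof}
Choose $x_0$ so large that $|A_\pm(z;\pm x_0,0)|\ge1/2$ for all $z$. Set
\[
c=e^{-2izx_0}\frac{B_-}{A_+}(z;x_0,0),\qquad
\check c=e^{-2izx_0}\frac{B_+}{A_-}(z;-x_0,0).
\]
Where $a\neq0$, the function $ve^{-\varphi/2}$ solves the Lax pair, and $v=(1/A_+,0)^T$ at $(x_0,0)$. The claims about $v$ follow from (c). By \eqref{S1}, $(b^*+c)/a=e^{-2izx_0}B_+^*/A_+$, evaluated at $(x_0,0)$. The other half is symmetric.
\end{proof}

Since $m_-\ne0$, the function $c$ has no zeros on $\cZ$. We may take $c_j=c$ in \eqref{norming}.

Fix $\vartheta\in(0,\pi/2)$ such that the sector $\Sigma=\{0\le\arg z\le\vartheta\}$ misses $\cZ$. Let $\cH^2$ be the Hardy space of the disc, transplanted conformally to $\C^+$. Its norm is that of $L^2(ds/(1+s^2))$.

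\begin{lemma}\label{unif}
The following hold uniformly in $(x,t)$.
\begin{enumerate}
\item[(i)] $|m_\pm|^2\le\exp\big(\frac12\|q_0\|_2^2\cot(\frac12\arg z)\big)$ for $0<\arg z\le\pi$.
\item[(ii)] The vectors $m_\pm$ are bounded in $\cH^2$, and for $z\ge0$
\begin{equation}\label{pos}
\re\frac{A_-A_+}{a}=\frac12+\frac{|m_-|^2+|m_+|^2}{4|a|^2}.
\end{equation}
\item[(iii)] $|A_\pm-1|+|2izB_+-q|\lesssim|z|^{-1/2}$ for $\im z\ge\max(1,|\re z|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $m_-=(f,g)^T$ and $\im z>0$, equation \eqref{L} gives
\[
\partial_x|m_-|^2=4\re\zeta\,\re(q\bar fg)-4\im z\,|g|^2\le\frac{(\re\zeta)^2}{\im z}|q|^2|m_-|^2 .
\]
Apply Gronwall's inequality and conservation of mass. The bound on $m_+$ follows by symmetry.

(ii) For $z\ge0$,
\[
2\re(A_-A_+\bar a)-|a|^2=|A_-A_+|^2-|zB_-B_+|^2=\tfrac12(|m_-|^2+|m_+|^2),
\]
which is \eqref{pos}. The left side of \eqref{pos} is a bounded harmonic function in $\Sigma$. By (i) it is bounded uniformly in $(x,t)$ on the rays $\arg z=\vartheta$ and $\arg z=\vartheta/2$. Harmonic measure at $Re^{i\vartheta/2}$ dominates a fixed multiple of $ds/R$ on $[R,2R]$. Hence $\int_R^{2R}|m_\pm|^2ds\lesssim R$ for all $R>0$. On the negative axis $|m_\pm|\le1$.

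(iii) The function $d=2izB_+-qA_+$ satisfies
\[
d_x=-2izd-(q_x+\tfrac i2|q|^2q)A_+,\qquad \partial_xA_+=\bar qd/(2i).
\]
Integrate from $+\infty$. By (a), (i) and Young's inequality, $\|d\|_{L^\infty_x}\lesssim|z|^{-1/2}$ and $\|d\|_{L^2_x}\lesssim|z|^{-1}$. So $A_+-1=O(1/|z|)$, and likewise for $A_-$.
\end{proof}

\begin{lemma}\label{trace}
If $A_-(\cdot\,;x,t)$ has no zeros in $\Sigma$, then its logarithm there, normalized to vanish at infinity, equals $-\frac i2\int_{-\infty}^x|q|^2$ at $z=0$. The logarithm of $a_>$ on the ray $\arg z=\vartheta$, normalized in the same way, tends to $-\frac i2\fm((\xi,\infty))$ at $0$. Finally, $\|q_0\|_2^2=\fm(\R)$.
\end{lemma}

\begin{proof}
The function $A_-$ is continuous and nonzero for $(x,z)\in[-\infty,\infty]\times[0,\infty]$. It equals $1$ if $x=-\infty$ or $z=\infty$, and it equals $a$ if $x=+\infty$. By \eqref{L}, it equals $\exp(-\frac i2\int_{-\infty}^x|q|^2)$ if $z=0$. Taking a continuous logarithm on this rectangle proves the first claim, including the case $x=+\infty$.

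Along the ray, the logarithm of $(z-z_j)/(z-\bar z_j)$ tends to $-2i(\pi-\arg z_j)$ at $0$. Dominated convergence in \eqref{fact} now gives the second claim, and also $\log a(0)=-\frac i2\fm(\R)$. The third claim follows.
\end{proof}

\section{Deformation to a $\dbar$-Problem}\label{s:def}

In Sections \ref{s:def}--\ref{s:gauge} we assume $\dist(\xi,K)\ge\eps$, where $\eps\le1$, and $t\geq2$. Constants depend only on $q_0$ and $\eps$. We write
\[
z=s+iy,\qquad k=z-\xi=\tau+iy,\qquad\lambda=\jp{\xi}^{1/2},
\]
so that $|e^{\varphi}|=e^{-8t\tau y}$.

Since $\kappa$ is bounded near $\xi$, the functions $a_<^{\pm1}$ are analytic and uniformly bounded for $\tau>0$, with $a_<^*=1/a_<$. The same holds for $a_>$ when $\tau<0$. The conjugated Beals--Coifman row vector is
\[
\bN^{(1)}=\begin{cases}(A_-/a_>,\ B_+/a_<),&z\in\C^+,\\ (A_+^*/a_<^*,\ B_-^*/a_>^*),&z\in\C^-.\end{cases}
\]
Define $g$ on the real line and $h$ on the quadrants $\tau y\le0$ by
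\[
g=\begin{cases}\rho\,a_<^{-2},&\tau>0,\\-(b/a)\,a_>^2,&\tau<0,\end{cases}
\qquad
h=\begin{cases}-(c/a)^*a_<^{-2},&\tau>0,\\-(\check c/a)\,a_>^2,&\tau<0.\end{cases}
\]
Fix a real $\eta\in C_0^\infty(\R)$, equal to $1$ near $K$ and supported within $\eps/2$ of $K$. For $\pm\tau>0$ let $\ell=\log(\pm k)$, with the principal branch.

\begin{lemma}\label{decomp}
There are constants $r=r(\xi),r_1,r_2$, all $O(1/\lambda)$, with the following property. If
\[
g_0=\sgn(\tau)\,re^{2i\kappa(\xi)\ell},\qquad g_1=\sgn(\tau)\,k(r_1+r_2\ell)e^{2i\kappa(\xi)\ell},
\]
then $g=(g_0+g_1)e^{-k^2}+\eta h+p$ almost everywhere on $\R$, where
\[
p(\xi)=p'(\xi)=0,\qquad\|p\|_{H^2}\lesssim1,\qquad|p(s)|+|p'(s)|\lesssim\jp{s}^{-1/2}.
\]
\end{lemma}

\begin{proof}
Every $f\in H^{2,2}$ satisfies $|f|+|f'|\lesssim\jp s^{-1/2}$. For $|\tau|\ge\eps/8$, the factors $a_<^{-2}$ and $a_>^2$ in $g$ and $h$ have bounded derivatives. The bounds in this region therefore follow from $g-\eta h=(1-\eta)g+\eta(g-h)$, fact (b) and Lemma \ref{div}.

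For $|\tau|\le\eps/4$ we have $g=\sgn(\tau)\,b|a|^{-1}e^{i\arg(a_>/a_<)}$. Let $\chi$ be a smooth cutoff equal to $1$ on $[-\eps/3,\eps/3]$ and supported in $[-\eps/2,\eps/2]$. By \eqref{fact}, up to a function with bounded derivatives,
\[
\arg\frac{a_>}{a_<}=-\,\mathrm{p.v.}\!\int\frac{\sgn(\tau')\chi(\tau')\kappa(\xi+\tau')}{\tau'-\tau}\,d\tau'.
\]
The Taylor polynomial $\kappa(\xi)+\kappa'(\xi)\tau'$ contributes $2(\kappa(\xi)+\kappa'(\xi)\tau)\log|\tau|$ plus a smooth function. The Taylor remainder times $\sgn(\tau')\chi(\tau')$ is bounded in $H^2$, and so is its Hilbert transform. Thus
\[
g=\sgn(\tau)|\tau|^{2i\kappa(\xi)}e^{2i\kappa'(\xi)\tau\log|\tau|}f(\tau),\qquad
\|f\|_{H^2}\lesssim1,\quad|f|+|f'|\lesssim1/\lambda .
\]
Take $r=f(0)$, $r_1=f'(0)$ and $r_2=2i\kappa'(\xi)r$. The function
\[
e^{2i\kappa'(\xi)\tau\log|\tau|}f-(r+r_1\tau+r_2\tau\log|\tau|)e^{-\tau^2}
\]
vanishes at $0$ together with its derivative. Its first derivative is $O(1/\lambda)$ and its second is $O(1+|f''|+\log^2|\tau|)$. By Hardy's inequality, its product with $\sgn(\tau)|\tau|^{2i\kappa(\xi)}$ obeys the required bounds.
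\end{proof}

Extend $p$ to the plane by $\cE p=p(s)+i(p(s+y)-p(s))$. Then
\begin{equation}\label{Ep}
\dbar\cE p=\tfrac{i-1}2\big(p'(s+y)-p'(s)\big).
\end{equation}
Extend $\eta$ as $\eta(s)+iy\eta'(s)$ times a smooth cutoff in $y$, chosen so that $\eta=1$ near $\cZ\cup\overline{\cZ}$ and $|\dbar\eta|\lesssim|y|$. Let $\omega$ be a smooth real function of $|y/\tau|$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. Define
\[
G=\omega\big[(g_0+g_1)e^{-k^2}+\cE p\big]+\eta h\qquad(\tau y<0).
\]
From now on $G$, $g_0$, $g_1$, $\cE p$ and $h$ are set equal to $0$ where $\tau y>0$. Put
\[
\bN^{(2)}=\bN^{(1)}\mat{1}{Ge^{-\varphi}}{zG^*e^{\varphi}}{1}\mat100\lambda .
\]
The middle factor is triangular in each quadrant.

\begin{lemma}
For fixed $(x,t)$, the row $\bN^{(2)}$ is bounded and continuous on $\C\setminus\{\xi\}$. It satisfies
\[
\dbar\bN^{(2)}=\bN^{(2)}W,\qquad
W=\mat{0}{\lambda e^{-\varphi}\,\dbar G}{\lambda^{-1}ze^{\varphi}(\dbar G)^*}{0},
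\]
where $\dbar G$ is computed in the open quadrants with $\dbar h=0$.
\end{lemma}

\begin{proof}
By \eqref{S1} and \eqref{S2}, the two boundary values of $\bN^{(2)}$ on $\R$ agree. They equal $(a_<A_+^*,\lambda B_+/a_<)$ for $\tau>0$ and $(A_-/a_>,\lambda a_>B_-^*)$ for $\tau<0$.

Near $\cZ\cup\overline\cZ$ the function $G-h$ is $C^1$, and in each quadrant only one entry of $\bN^{(1)}$ is singular. If $G$ is replaced by $h$, the corresponding entry of $\bN^{(2)}$ becomes
\[
a_<v_1,\qquad \lambda a_>\check v_1/\zeta,\qquad(a_>\check v_2)^*,\qquad\lambda(a_<v_2/\zeta)^*
\]
in the first, second, third and fourth quadrant of $k$. These are regular by Lemma \ref{div}. Boundedness at infinity follows from $sp(s)\in L^\infty$, and the equation follows from triangularity.
\end{proof}

\section{The Model Problem and Large-Time Asymptotics}

Let $G^\#=(\omega-1)g_0$ for $|y|<|\tau|$, and $G^\#=0$ elsewhere. The model problem asks for a bounded matrix $\bN^{\rm PC}$, analytic off the rays $|y|=|\tau|$ and tending to $I$, such that
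\[
P=\bN^{\rm PC}\mat{1}{\lambda G^\#e^{-\varphi}}{\lambda^{-1}\xi(G^\#)^*e^{\varphi}}{1}
\]
has no jumps. This is the parabolic cylinder problem of \cite[\S5]{LPS2}, with the parameters $(\xi,r_\xi)$ there replaced by
\[
\xi'=\xi/\lambda^2,\qquad r'=\lambda r\,(8t)^{-i\kappa(\xi)}e^{4it\xi^2}.
\]
These range over a compact subset of $\{1-\xi'|r'|^2>0\}$. The explicit solution \cite[\S5, Appendix D]{LPS2} has determinant $1$, is uniformly bounded, and has the uniform expansion
\begin{equation}\label{PC}
\bN^{\rm PC}=I+\frac{m^{(0)}}{\sqrt{8t}\,k}+O\Big(\frac1{t|k|^2}\Big),\qquad
im^{(0)}_{12}=\frac{\sqrt{2\pi}\,e^{i\pi/4-\pi\kappa(\xi)/2}}{-\xi'\,\overline{r'}\,\Gamma(-i\kappa(\xi))}.
\end{equation}
Here $m^{(0)}$ is off-diagonal, and the formula is read by continuity when $\xi'r'=0$. The matrix $P$ has the same properties. Thus $2i\lim_{z\to\infty}zP_{12}=\lambda q_\rad$.

We have $\dbar P=PW_0$ and $W=W_0+W_1+W_2$, where
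\begin{gather*}
W_0=\dbar\omega\mat0{\lambda g_0e^{-\varphi}}{\lambda^{-1}\xi g_0^*e^{\varphi}}0,\qquad
W_1=\dbar\omega\mat0{\lambda g_1e^{-\varphi}}{\lambda^{-1}(\xi g_1^*+kg_0^*)e^{\varphi}}0,\\
W_2=\mat0{\lambda\Theta e^{-\varphi}}{\lambda^{-1}(z\Theta^*+kg_1^*\dbar\omega)e^{\varphi}}0,\\
\Theta=\big[(g_0+g_1)(e^{-k^2}-1)+\cE p\big]\dbar\omega+\omega\,\dbar\cE p+h\,\dbar\eta .
\end{gather*}

\begin{lemma}\label{parity}
The matrix $\iint_\C PW_1P^{-1}$ is diagonal.
\end{lemma}

\begin{proof}
Under $k\mapsto-k$, the functions $\varphi$ and $g_1$ are even, while $g_0$ and $\dbar\omega$ are odd. So $W_0$ is even and $W_1$ is odd. It follows that $\sigma_3P(-k)\sigma_3$ solves the same equation as $P(k)$, and the two agree by Liouville's theorem. Since $W_1(-k)=\sigma_3W_1(k)\sigma_3$, the integral commutes with $\sigma_3$.
\end{proof}

\begin{lemma}\label{West}
We have $\|W_1\|_{L^1(\C)}\lesssim t^{-1}\log t$ and $\|W_2\|_{L^1(\C)}\lesssim\lambda t^{-5/4}$. Moreover
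\[
\iint_\C\frac{|W_1|+|W_2|}{|k-k'|}\,d\tau\,dy\lesssim
\begin{cases}t^{-1/3}&\text{for all }k',\\ t^{-5/6}&\text{if }|\re k'|\ge\eps/4.\end{cases}
\]
\end{lemma}

\begin{proof}
The estimates for $W_1$ follow by scaling from $|W_1|\lesssim(1+|\log|k||)e^{-t|k|^2}$.

On the support of $W_2$ we have $|y|\lesssim|\tau|$. So the exponentials are at most $e^{-t|\tau y|-2\delta ty^2}$ for some $\delta>0$, and powers of $\jp y$ can be absorbed. We claim that
\begin{equation}\label{W2}
|W_2|\lesssim\jp\tau^{1/2}e^{-t|\tau y|},\qquad
|W_2|\lesssim\lambda\jp\tau F\,e^{-t|\tau y|-\delta ty^2}
\end{equation}
for some $F$ with $\|F(\cdot,y)\|_{L^2}\lesssim|y|$.

For the first bound, use $\lambda+|z|/\lambda\lesssim\jp s^{1/2}\jp\tau^{1/2}\jp y$, formula \eqref{Ep}, and the pointwise bounds of Lemma \ref{decomp}. These give in particular $|\cE p|\lesssim|k|/\lambda$ for $|k|\le1$.

For the second, use $|z|/\lambda\lesssim\lambda\jp\tau$. The terms containing $\dbar\omega$ are supported where $|\tau|\sim|y|$. They contribute $O(|y|^{1/2})$ to $F$, because $|\cE p|\lesssim|k|^{3/2}$. The term \eqref{Ep} has $L^2_\tau$ norm $O(|y|)$. The term $h\,\dbar\eta$ is $O(|y|)$ with compact support. This proves \eqref{W2}.

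By the Cauchy--Schwarz inequality in $\tau$,
\[
\|W_2\|_1\lesssim\lambda\int_0^\infty y\big((ty)^{-1/2}+(ty)^{-3/2}\big)e^{-\delta ty^2}dy\lesssim\lambda t^{-5/4}.
\]
Now let $k'=\tau'+iy'$ and $0<\beta<1$. From $|k-k'|\ge|\tau-\tau'|^\beta|y-y'|^{1-\beta}$ we get
\[
\int\frac{|W_2|}{|k-k'|}\,dy\lesssim\jp\tau^{1/2}\big(t|\tau||\tau-\tau'|\big)^{-\beta}.
\]
Integrate this with $\beta=1/3$ for $|\tau|\le1$ and $\beta=5/6$ for $|\tau|>1$. If $|\tau'|\ge\eps/4$, take $\beta=5/6$ throughout.
\end{proof}

\begin{proof}[Proof of \eqref{T1a}]
The row $\bN^{(3)}=\bN^{(2)}P^{-1}$ is bounded and tends to $(1,0)$ along the line $\tau=0$. It satisfies $\dbar\bN^{(3)}=\bN^{(3)}V$ with $V=P(W_1+W_2)P^{-1}$. By Liouville's theorem,
\begin{equation}\label{inteq}
\bN^{(3)}(z')=(1,0)+\frac1\pi\iint\frac{\bN^{(3)}(z)V(z)}{z'-z}\,ds\,dy .
\end{equation}
For large $t$, Lemma \ref{West} gives $\|\bN^{(3)}-(1,0)\|_\infty\lesssim t^{-1/3}$.

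Let $z'\to\xi+i\infty$ vertically. On this line $G=0$, so $2iz'\bN^{(2)}_2\to\lambda q$ by Lemma \ref{unif}(iii). Dominated convergence applies in \eqref{inteq}, since $V$ is supported in $|y|\lesssim|\tau|$. Hence
\begin{equation}\label{err}
\lambda(q-q_\rad)=\frac{2i}\pi\iint V_{12}+O\big(t^{-1/3}\|V\|_1\big).
\end{equation}
By Lemmas \ref{parity} and \ref{West}, the right side is $O(\lambda t^{-5/4}+t^{-4/3}\log t)$.
\end{proof}

\begin{proof}[Proof of optimality]
Let $3/2<\beta<2$ and $\rho=s_+^\beta\chi(s)$, where $\chi\in C_0^\infty$ is small and is a nonzero constant near $0$. By (d), $\rho$ comes from data in $H^{2,2}$ with $K=\emptyset$. At $\xi=0$ we have $a_<=1$, $g=p=\rho$, $P=I$, $W_1=0$ and $q_\rad=0$. Stokes' theorem turns \eqref{err} into
\[
q(0,t)=-\frac1\pi\int_0^\infty s^\beta\chi(s)e^{-4its^2}ds+O(t^{-19/12}).
\]
The integral is asymptotic to a nonzero multiple of $t^{-(\beta+1)/2}$, and $\beta$ can be arbitrarily close to $3/2$.
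\end{proof}

\section{Gauge Transformation}\label{s:gauge}

We prove \eqref{T1b}. Together with \eqref{T1a} it gives \eqref{T1c}.

Suppose first that $|\xi|\ge\eps/4$. On the rays $\arg z=\pm\vartheta$ we have $|k|\gtrsim1$, so $\bN^{(2)}=(1,0)+O(t^{-1/3})$ there. On these rays $G$ is bounded, and $|zG^*e^\varphi|\lesssim|y|e^{-\delta ty^2}$. Hence $A_-/a_>$ and $A_+/a_<$ tend to $1$ uniformly on $\arg z=\vartheta$.

By \eqref{pos}, for large $t$ we have $\re(A_-A_+/a)\ge1/2$ on $\partial\Sigma$, and therefore in $\Sigma$. So $A_-$ has no zeros in $\Sigma$. Lemma \ref{trace} gives
\[
-\frac i2\Big(\int_{-\infty}^x|q|^2-\fm((\xi,\infty))\Big)=\log\frac{A_-(0)}{a_>(0)}=\log\bN^{(2)}_1(0),
\]
with the principal logarithm. At $z=0$ we have $\bN^{(3)}=(1,0)+O(t^{-5/6})$ by Lemma \ref{West}, and $P_{11}=1+O(1/t)$ by \eqref{PC}. So the right side is $O(t^{-5/6})$.

If $|\xi|<\eps/4$, the interval $[\xi,\eps/4]$ is at distance at least $\eps/2$ from $K$. The corresponding $x$-interval has length $O(t)$. On it $|q|^2=|q_\rad|^2+O(t^{-7/4})$, and the integral of $|q_\rad|^2$ over it is $\fm((\xi,\eps/4])$. Combining this with the result at $\eps/4$ completes the proof of Theorem \ref{T1}.

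\section{The Soliton Component}\label{s:sol}

For a matrix function $M$ on the real $z$-axis, put $M^\sharp=\sigma_1\overline M\sigma_1$ for $z>0$ and $M^\sharp=\sigma_2\overline M\sigma_2$ for $z<0$, where the $\sigma_i$ are the Pauli matrices. This operation is multiplicative. In the notation \eqref{M}, it replaces $A_\pm,B_\pm$ by $A_\mp^*,B_\mp^*$. Write
\[
\zeta_j=\sqrt{z_j},\qquad E_j=\zeta c_j^+e^{\varphi},\qquad \fm_\sol=\sum_j4n_j(\pi-\arg z_j).
\]
Since $\cZ$ is compact and misses $[0,\infty)$, we have $\inf_j\im\zeta_j>0$. The Blaschke condition then gives $\sum n_j\re\zeta_j<\infty$.

\begin{lemma}\label{dress}
The solutions $q_N$ exist and are Schwartz in $x$. They converge uniformly on $\R^2$ to a bounded function $q_\sol$. Their Jost matrices $M_N$ are bounded on $\C^+$ uniformly in $N,x,t$, and converge to a matrix $M_\sol$ such that
\begin{gather*}
\det M_\sol=\cB,\qquad M_\sol=\cB M_\sol^\sharp\ \text{ a.e. on }\R,\\
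M_\sol\,(1,-E_j)^T=O((z-z_j)^{n_j}).
\end{gather*}
Lemma \ref{unif}\textup{(iii)} holds for $M_\sol$ and $q_\sol$.
\end{lemma}

\begin{proof}
We work in the $\zeta$-plane; in this proof $f^*(\zeta)=\overline{f(\bar\zeta)}$. We seek $U_N$ such that, for $j\le N$, the vector $U_N(1,-E_j)^T$ vanishes to order $n_j$ at $\zeta_j$, and $U_N(-E_j^*,1)^T$ vanishes to order $n_j$ at $\bar\zeta_j$.

Start from $I$ and multiply repeatedly on the left by factors
\begin{equation}\label{BP}
I-\frac{2\re\zeta'}{\zeta+\overline{\zeta'}}\,\Pi,\qquad\zeta'\in\{\zeta_j,\bar\zeta_j\}.
\end{equation}
Here $\Pi$ is the orthogonal projection onto the leading Taylor coefficient at $\zeta'$ of the vector in question. The order of vanishing of that vector cannot exceed that of the determinant, so each factor raises it by exactly one. The resulting $U_N$ is contractive for $\re\zeta>0$ and unitary on $i\R$. It depends real-analytically on the Taylor coefficients of the $E_j$, also where they vanish, and
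\[
\det U_N=\fb_N\fb_N^*,\qquad\fb_N=\prod_{j\le N}\Big(\frac{\zeta-\bar\zeta_j}{\zeta+\zeta_j}\Big)^{n_j}.
\]
The quotient of two rational matrices with these properties has no poles for $\re\zeta\ge0$, and none elsewhere by reflection. So $U_N$ is determined by $U_N(\infty)=I$, and therefore $U_N=\sigma_1U_N^*\sigma_1$.

Put $M_N=U_N/\fb_N$. Its determinant is the partial Blaschke product $\cB_N$. The symmetry just proved gives $M_N=\cB_NM_N^\sharp$ for $z>0$, and unitarity gives the same for $z<0$. Continuing both identities analytically yields $M_N(-\zeta)=\sigma_3M_N(\zeta)\sigma_3$.

The vanishing conditions on $\Phi=U_Ne^{-\varphi\sigma_3/2}$ do not involve $(x,t)$. So $\Phi_x\Phi^{-1}$ and $\Phi_t\Phi^{-1}$ are polynomials in $\zeta$. As usual in the dressing method, expansion at infinity identifies them with the Lax matrices of $q_N=2i\lim_{\zeta\to\infty}\zeta(M_N)_{12}$.

As $x\to\pm\infty$, the Taylor coefficients of $E_j^{\pm1}$ decay exponentially. So $M_N$ tends to $\diag(\cB_N,1)$, respectively $\diag(1,\cB_N)$, exponentially fast with all $x$-derivatives. Thus $q_N$ is Schwartz and $M_N$ is its Jost matrix.

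Since $\sum n_j\re\zeta_j<\infty$, the products of the factors \eqref{BP} converge, uniformly in $(x,t)$, away from the closure of the set of poles. This region includes a neighborhood of $\zeta=\infty$ and every point of the closed first quadrant with $\zeta^2\notin\cZ\cap\R$. Finally, $|\fb_N|$ is bounded below in the first quadrant, uniformly in $N$. The remaining assertions follow.
\end{proof}

\begin{lemma}\label{tight}
We have $\|q_\sol(t)\|_2^2=\fm_\sol$. For every $\delta>0$ there are sets $S_t\subset\R$, of measure bounded uniformly in $t$, with $\int_{\R\setminus S_t}|q_\sol(t)|^2\le\delta$. Also $q_N(t)\to q_\sol(t)$ in $L^2$, uniformly in $t$.
\end{lemma}

\begin{proof}
By Lemma \ref{trace} and Fatou's lemma, $\|q_N\|_2^2$ and $\|q_\sol\|_2^2$ are at most $\fm_\sol$. Choose $n$ and small disjoint closed discs $D_j\subset\C^+$ about $z_j$, $j\le n$, containing no other eigenvalue, so that
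\[
\sum_{j\le n}4n_j\min_{D_j}(\pi-\arg z)\ge\fm_\sol-\delta/2 .
\]
Let $N\ge n$ and $z\in\bigcup\partial D_j$. The Green's function of \eqref{L} with potential $q_N(t)$ is built from the Jost solutions. It is bounded by $Ce^{-\im z|x-x'|}/|\cB(z)|$, with $C$ independent of $N$ and $t$. By a Neumann series, there is $\theta>0$, independent of $N$ and $t$, such that no potential within $2\theta$ of $q_N(t)$ in $L^\infty$ has an eigenvalue on these circles.

Take $f=\chi(|q_N|^2/\theta^2)q_N\in C_0^\infty$, where $0\le\chi\le1$ is smooth, $\chi=0$ on $[0,1]$, and $\chi=1$ on $[4,\infty)$. Apply the argument principle along the segment from $q_N$ to $f$. It shows that $f$ has $n_j$ eigenvalues in $D_j$, counted with multiplicity. By Lemma \ref{trace},
\[
\int_{|q_N|\ge\theta}|q_N|^2\ge\|f\|_2^2\ge\fm_\sol-\delta/2 .
\]
The set $\{|q_N(t)|\ge\theta\}$ has measure at most $\fm_\sol/\theta^2$. Since $q_N\to q_\sol$ uniformly, for large $N$ it carries mass at least $\fm_\sol-\delta$ of $q_\sol(t)$. All three claims follow.
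\end{proof}

\section{Soliton Resolution}\label{s:res}

To prove \eqref{T2a}, take any sequence $(x_n,t_n)$ with $t_n\to+\infty$. It suffices to show that $(q-q_\sol)(x_n,t_n)\to0$ along a subsequence. We mark quantities evaluated at $(x_n,t_n)$ with the index $n$. By Lemmas \ref{unif} and \ref{dress} we may assume that:
\begin{itemize}
\item $\xi_n\to\xi_0\in[-\infty,\infty]$;
\item $M^n\to M^\infty=(m_-^\infty,m_+^\infty)$ and $M^n_\sol\to M_\sol^\infty$, weakly in $\cH^2$ and locally uniformly in $\C^+$;
\item if $\xi_0$ is finite, then $y_n=x_n+4t_n\xi_0$ satisfies either $y_n=O(\log t_n)$, which we call the \emph{central case}, or $y_n/\log t_n\to\pm\infty$ with a fixed sign.
\end{itemize}
Then $\det M^\infty=a$. The matrix $M_\sol^\infty$ is bounded, has determinant $\cB$, and satisfies $M^\infty_\sol=\cB(M^\infty_\sol)^\sharp$.

\subsection{The spectrum on either side of $\xi_0$}

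\begin{lemma}\label{sides}
The first columns of $M^\infty$ and $a(M^\infty)^\sharp$ agree a.e.\ on $(\xi_0,\infty)$, and the second columns agree a.e.\ on $(-\infty,\xi_0)$. The singular inner factor defined by $\nu|_{(\xi_0,\infty)}$ divides $m_-^\infty$, and the one defined by $\nu|_{(-\infty,\xi_0)}$ divides $m_+^\infty$.
\end{lemma}

\begin{proof}
We treat the right side; the left is symmetric. For $\chi\in C_0^\infty(\{\re z>\xi_0\})$, Stokes' theorem gives
\[
\int_\R\chi e^{\varphi_n}m_+^n\,ds=2i\iint_{\C^+}e^{\varphi_n}m_+^n\,\dbar\chi .
\]
On the support of the right-hand integrand, $e^{\varphi_n}\to0$ boundedly and $|m^n_+|\lesssim(\im z)^{-1/2}$. So $e^{\varphi_n}m_+^n\to0$ weakly in $L^2_{\rm loc}(\xi_0,\infty)$. The first claim follows from \eqref{S1}.

Let $s_0>\xi_0$ be a spectral singularity. Choose a small half-disc about $s_0$ such that $a\ne0$ on its closed arc; almost every radius will do. The functions $v^n$ of Lemma \ref{div} are uniformly bounded on the diameter. By Lemma \ref{unif}(i) they are also uniformly bounded on the arc, and hence inside. In the limit, $|m_-^\infty|\lesssim|a|$ in the half-disc. So near $s_0$ the singular measure of each nonzero entry of $m_-^\infty$ dominates that of $a$.
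\end{proof}

\subsection{An atom at $\xi_0$}

An atom of $\nu$ at $\xi_0$ contributes to \eqref{fact} the factor $e^{i\sigma w}$, where
\[
w=\frac1{\xi_0-z}\in\C^+,\qquad\sigma=\tfrac12|\xi_0|\,\nu(\{\xi_0\}).
\]
For $f$ in a Hardy space, let $\ord f$ be the supremum of those $\sigma'$ for which $e^{i\sigma'w}$ divides $f$. By the canonical factorization, $\ord$ is additive on products of scalar functions, and
\[
\ord f=-\limsup_{Y\to+\infty}Y^{-1}\log|f|_{w=iY}.
\]

\begin{lemma}\label{atom}
Suppose $\sigma>0$. Then $\ord m_-^\infty+\ord m_+^\infty\ge\sigma$. In the central case $\ord m_\pm^\infty\ge\sigma/2$.
\end{lemma}

\begin{proof}
We use $w$ as the variable and drop the index $n$. For large $L$, the half-plane $\im w\ge L$ corresponds to a small disc tangent to $\R$ at $\xi_0<0$. There $m_\pm$ and $(\zeta c)^{\pm1}$ are bounded uniformly in $n$. By Cauchy's estimate, so are their $w$-derivatives once $L$ is increased by $1$.

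Write $F\equiv0$ if $e^{-i\sigma w}F$ is bounded on the half-plane, with a bound that may depend on $n$. This relation is preserved by differentiation, again after increasing $L$ by $1$. By the Phragm\'en--Lindel\"of principle,
\begin{equation}\label{PL}
F\equiv0\quad\Longrightarrow\quad|F(w)|\le e^{-\sigma(\im w-L)}\sup_{\im w'=L}|F(w')|.
\end{equation}
Lemma \ref{div} says that $m_-\equiv Em_+$, where $E=\zeta ce^{\varphi}$.

Let $f_i$ and $g_i$ be the entries of $m_-$ and $m_+$. Differentiate $f_l\equiv Eg_l$, multiply by $g_i$, and use $Eg_i\equiv f_i$. This gives
\[
f_l'g_i-f_ig_l'-\frac{E'}{E}f_ig_l\equiv0,\qquad\frac{E'}E=\frac{8it(z-\xi_n)}{w^2}+O(1).
\]
Divide by $t$ and apply \eqref{PL}. Since $|z-\xi_n|\ge\im z\ge|w|^{-2}$, we obtain, uniformly in $n$,
\begin{equation}\label{prod}
|m_-|\,|m_+|\lesssim|w|^4\big(e^{-\sigma\im w}+t^{-1}\big).
\end{equation}
Letting $n\to\infty$ proves the first claim.

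For the second, put $F^\dagger(w)=\overline{F(-\bar w)}$. This operation fixes $e^{i\sigma w}$, so it respects $\equiv$. Let $S_\pm=m_\pm^Tm_\pm^\dagger$, which equals $|m_\pm|^2$ on the imaginary axis. Then $S_-\equiv US_+$ with $U=EE^\dagger$. The quadratic phases cancel in this product:
\[
U=(\zeta c)(\zeta c)^\dagger e^{-4iy_n/w}.
\]
Fix a small $\delta>0$. In the central case we can choose $L$ so large that $|U^{\pm1}|\lesssim t^\delta$ for $\im w\ge L$. On the line $\sigma\im w=\log t$, estimates \eqref{PL} and \eqref{prod} give
\[
|S_--US_+|\lesssim t^{\delta-1},\qquad|S_-\cdot US_+|\lesssim|w|^8t^{\delta-2}.
\]
For complex numbers, $\max(|\alpha_1|,|\alpha_2|)\le|\alpha_1-\alpha_2|+|\alpha_1\alpha_2|^{1/2}$. Hence $|S_\pm|\lesssim|w|^4t^{2\delta-1}$ on this line.

It follows that $w^{-4}e^{-i(1-2\delta)\sigma w}S_\pm$ is bounded, uniformly in $n$, on both edges of the strip $L\le\im w\le\sigma^{-1}\log t$. So it is bounded inside. Letting $n\to\infty$ gives $2\ord m_\pm^\infty\ge(1-2\delta)\sigma$, and $\delta$ was arbitrary.
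\end{proof}

\subsection{Proof of \eqref{T2a}}

Factor $a=\cB D_1D_2$ as follows. The function $D_1$ contains the part of the exponential in \eqref{fact} coming from $(\xi_0,\infty)$, and $D_2$ the part coming from $(-\infty,\xi_0)$. If there is an atom at $\xi_0$, we share $e^{i\sigma w}$ between them, using Lemma \ref{atom}, so that the share of $D_1$ divides $m_-^\infty$ and the share of $D_2$ divides $m_+^\infty$. In the central case we take equal shares. Set
\[
Y=M^\infty\diag(D_1,D_2)^{-1},\qquad X=Y(M_\sol^\infty)^{-1}.
\]

We have $|D_2|=1$ a.e.\ to the right of $\xi_0$, and $|D_1|=1$ a.e.\ to the left. By Lemma \ref{sides}, on each side one column of $Y$ equals the corresponding column of $\cB Y^\sharp$. Since $|\cB|=1$, the other columns agree too. Thus $Y=\cB Y^\sharp$, and so $X=X^\sharp$ a.e.\ on $\R$.

Both columns of $Y$ have length $|m_+^\infty|$ to the right of $\xi_0$, and length $|m_-^\infty|$ to the left. By Lemmas \ref{sides} and \ref{atom}, $Y$ is in the Smirnov class. Hence $Y\in\cH^2$ and $\cB X\in\cH^2$.

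We claim that $X$ is analytic at each $z_j$. Suppose first that we are in the central case and $\re z_j=\xi_0$. Then \eqref{cplus} says that $c_j^+=c_jD_2/D_1$. So $M^n\diag(D_1,D_2)^{-1}$ and $M^n_\sol$ both send $(1,-E_j^n)^T$ to a vector vanishing to order $n_j$. Since $\det M^n_\sol$ vanishes to exactly this order, their quotient is analytic at $z_j$. So is its limit $X$.

In every other case, $(x_n+4t_n\re z_j)/\log(|x_n|+t_n)$ tends to $+\infty$ or to $-\infty$. Since $|e^{\varphi_n(z_j)}|=e^{-2(x_n+4t_n\re z_j)\im z_j}$, each Taylor coefficient at $z_j$ of $e^{\varphi_n}$, respectively $e^{-\varphi_n}$, tends to zero. By \eqref{norming} and Lemma \ref{dress}, the same column of $M^\infty$ and of $M^\infty_\sol$ vanishes to order $n_j$. Again $X$ is analytic at $z_j$.

It follows that $X\in\cH^2$. The identity $X=X^\sharp$ gives $X_{11}=\overline{X_{22}}$ on $\R$, so both entries are constant. Since $\det X=1$, the product $X_{12}X_{21}=\sgn(z)|X_{12}|^2$ is constant on $\R$, and hence zero. Thus $X$ is a constant diagonal matrix.

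Finally let $z\to i\infty$ in $Y=XM_\sol^\infty$. Lemma \ref{unif}(iii) is uniform in $n$, so the two limits can be exchanged. The $(1,1)$ entries give $X_{11}=1$. The $(1,2)$ entries then give $\lim q(x_n,t_n)=\lim q_\sol(x_n,t_n)$. \qed

\subsection{Proof of \eqref{T2b}}

In terms of the real inner product of $L^2$,
\begin{multline*}
\|q-q_\sol-q_\rad\|_2^2=\|q\|_2^2-\|q_\sol\|_2^2-\|q_\rad\|_2^2\\
-2\jp{q-q_\sol,q_\sol}-2\jp{q-q_\rad,q_\rad}+2\jp{q_\rad,q_\sol}.
\end{multline*}
We have $\|q_\rad\|_2^2=\int2\kappa(s)s^{-1}ds$. By Lemmas \ref{trace} and \ref{tight}, the first three terms add up to $\nu(\R)$. The fourth tends to zero by \eqref{T2a} and Lemma \ref{tight}.

Since $K$ is closed and null, $q_\rad$ is approximated in $L^2$, uniformly in $t$, by its restrictions to compact sets of $\xi$ disjoint from $K$. On such a set, $\|q-q_\rad\|_2=O(t^{-3/4})$ by \eqref{T1a}, and $\|q_\rad\|_\infty=O(t^{-1/2})$. Using Lemma \ref{tight} once more, the last two terms tend to zero. This proves Theorem \ref{T2}. \qed

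\section{The Singular Measure}\label{s:sing}

\begin{proof}[Proof of Theorem \ref{T3}\textup{(i)}]
Remove the terms $\pm\frac i2|q_0|^2$ from \eqref{L} by a diagonal gauge and iterate. This writes $a$ as a series whose $n$th term is $z^n$ times an integral over $x_1<\dots<x_{2n}$. The integrand is $e^{2izl}$ times a function independent of $z$ of modulus $\prod|q_0(x_i)|$, where $0\le l\le|x_1|+|x_{2n}|$.

Since $l^m\le C^m(m!)^2e^{\delta\sqrt l}$, we get $|a^{(m)}|\le C^{m+1}(m!)^2$ on bounded subsets of $\overline{\C^+}$. If $a$ vanished to infinite order at $s_0\in\R$, Taylor's formula would give $\log|a(s)|\le C-1/(C|s-s_0|)$ near $s_0$. This contradicts the local integrability of $\log|a|$.

So near each real zero $s_0$, the function $|a(z)|$ is comparable to a power of $|z-s_0|$ in $\overline{\C^+}$. Thus $\cZ$ is finite and $\nu$ has no atoms. Hence $\nu=0$.
\end{proof}

For part (ii), let $\mathcal W$ be the Beurling algebra of functions $\int R(y)e^{2izy}dy$ with $e^{|y|^\gamma}R\in L^1$. It is preserved by the Hilbert transform, and the Wiener--L\'evy theorem holds in it.

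\begin{lemma}\label{half}
Let $f$ be bounded and analytic in $\C^+$, with Schwartz boundary values. Suppose that $f,zf\in\mathcal W$ and $z|f|^2\le1/2$ on $\R$. Then there is a Schwartz potential $q=O(e^{-|x|^\gamma})$, supported in $[0,\infty)$, such that $\cZ=\emptyset$, $\|q\|_2\lesssim\|f\|_2$, and $(A_+,B_+)=(a,af)$ at $x=0$.
\end{lemma}

\begin{proof}
Put $\kappa=-\frac1{2\pi}\log(1-s|f|^2)$, $a=\exp(-i\int\frac{\kappa\,ds}{s-z})$ and $\rho=fa/\bar a$. Then $\rho$ is Schwartz, and $\rho,z\rho\in\mathcal W$. By (d) and \eqref{fact}, there is a Schwartz potential with scattering coefficients $a$ and $b=af$. Lemma \ref{trace} bounds its mass.

By \eqref{S2}, $B_+/a-fe^{-2izx}A_-=B_-^*$. For $x\le0$ the left side is bounded and analytic in $\C^+$, while the right side is analytic and decaying in $\C^-$. So $B_-=0$, and hence $q=0$, for $x\le0$. At $x=0$ this gives $A_+=a$ and $B_+=af$.

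For the decay, write $\rho=\int Re^{2izy}dy$. Since $R,R'\in L^1(e^{|y|^\gamma}dy)$, we have $R=O(e^{-|y|^\gamma})$. Write also $(B_+,A_+-1)=\int_0^\infty(K_1,K_2)e^{2izy}dy$. Conjugate \eqref{S1}, divide by $\bar a$, and project onto positive frequencies. This gives the Marchenko equations
\begin{align*}
K_1(y)&=R(x+y)+\int_0^\infty R(x+y+y')\overline{K_2(y')}\,dy',\\
K_2(y)&=\frac i2\int_0^\infty R'(x+y+y')\overline{K_1(y')}\,dy'.
\end{align*}
For large $x$ both operators have norm at most $1/2$ on $L^2$ and on $L^\infty$. By Lemma \ref{unif}(iii), $|q(x)|\le\|K_1\|_\infty\lesssim e^{-x^\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}\textup{(ii)}]
Fix $\beta\in(2\gamma,1)$ and a large $\Lambda>0$. With $k=z+\Lambda$ and principal branches, define
\begin{gather*}
H=e^{1-\sqrt{1-ik}},\qquad F=\exp\Big(\frac z\Lambda H^2\Big[\frac ik+(-ik)^{-\beta}\Big]\Big),\\
f_1=\Lambda^{-1/2}H,\qquad f_2=\frac{1-F}{zf_1}.
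\end{gather*}
Near $k=0$,
\begin{equation}\label{logF}
\log F=-i/k-(-ik)^{-\beta}+O(1).
\end{equation}
In $\overline{\C^+}$ we have $\re(-i/k)\le0$ and $\re(-ik)^{-\beta}\gtrsim|k|^{-\beta}$. It follows that $|f_i|\lesssim\Lambda^{-1/2}|H|$ on $\overline{\C^+}$, uniformly in $\Lambda$. So $\|f_i\|_2\lesssim\Lambda^{-1/2}$, and $z|f_i|^2\le1/2$ on $\R$ if $\Lambda$ is large.

Next we check that $f_i,zf_i\in\mathcal W$. Consider the disc of radius $\theta|k|^{2-\beta}$ about a real $k$ with $0<|k|\le1$, where $\theta$ is small. By \eqref{logF}, $|F|\lesssim e^{-\theta|k|^{-\beta}}$ on this disc. About real $k$ with $|k|\ge1$, the $f_i$ are analytic in discs of radius $1/2$ and decay rapidly. Cauchy's estimates show that the $f_i$ are Schwartz and that
\[
\|\partial^nf_i\|_1+\|\partial^n(zf_i)\|_1\le C^{n+1}n^{2n/\beta}.
\]
So the Fourier transforms of $f_i$ and $zf_i$ are $O(e^{-|y|^{\beta/2}/C})$. This suffices, since $\beta/2>\gamma$.

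Let $q^{(i)}$ be the potential given by Lemma \ref{half} for $f_i$, and let $a_i$ be its coefficient $a$. Set
\[
q_0(x)=q^{(1)}(x)-\overline{q^{(2)}(-x)} .
\]
Then $q_0$ is Schwartz, $q_0=O(e^{-|x|^\gamma})$, and $\|q_0\|_2^2\lesssim1/\Lambda$. At $x=0$ we have $(A_+,B_+)=(a_1,a_1f_1)$ and $(A_-,B_-)=(a_2,a_2f_2)$. Therefore
\[
a=a_1a_2(1-zf_1f_2)=a_1a_2F .
\]
The only zero of this function in $\overline{\C^+}$ is $-\Lambda$. By \eqref{logF}, its singular inner factor is $e^{-i/(z+\Lambda)}$. Hence $\nu=\frac2\Lambda\,\delta_{-\Lambda}$.
\end{proof}

\end{document}
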